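# Fermi-edge singularity after a boundary quench in the open XXZ spin chain

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the open XXZ chain after a sudden change of one boundary magnetic field, for every anisotropy $\Delta>0$ and every magnetisation strictly between zero and saturation. We prove that, in the half-infinite chain, the distribution of the injected energy has a power-law threshold, and we deduce the corresponding algebraic law for the Loschmidt amplitude. We compute the exponent and the amplitude. No hypothesis on complex Bethe roots is used.

## 1 Introduction

The simplest way to drive an open spin chain out of equilibrium is to change one of its boundary fields suddenly. Let $\psi_1$ be the ground state before the change, and $H_2$ the new Hamiltonian, with ground state energy $E_2$. The response is encoded in the Loschmidt amplitude $\mathcal G(t)=\langle\psi_1|e^{-it(H_2-E_2)}|\psi_1\rangle$, which is the Fourier transform of the distribution $\mathcal P$ of the injected energy. Abetian, Kitanine and Terras [1] computed one term of its spectral expansion, the overlap of the two ground states of the massive XXZ chain. They pointed to the excited states, the dynamics and the massless case as the next goals. Overlaps for certain non-diagonal boundary fields have since been treated in [2].

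When the chain is gapless, no single term matters. Each overlap is expected to vanish as the length $L$ grows [3], and their sum should produce a power law at the threshold of $\mathcal P$. This is the Fermi-edge singularity. Nozières and De Dominicis derived it for free fermions [4], for which rigorous results can be found in [5, 6]. For interacting chains the law is predicted by bosonisation [7] and boundary conformal field theory [8], and the Bethe Ansatz has been used to evaluate the predicted exponents [9]. We know of no proof for an interacting lattice model.

We prove it here for the Hamiltonian of [1] at non-zero magnetisation, where the chain is gapless for every $\Delta>0$. The boundary fields may take any values below the upper critical field $\Delta+1$. Taking $L\to\infty$ first, we show that
$$\mathcal P([0,\omega])\sim\frac{\mathcal A}{\Gamma(1+\alpha)}\Big(\frac{\omega}{\pi v_F}\Big)^{\alpha},\qquad \omega\to0 .$$
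Here $v_F$ is the Fermi velocity, $\alpha$ is the square of a dressed phase shift, and $\mathcal A>0$ is explicit.

The closest microscopic approach is that of Kitanine, Kozlowski, Maillet, Slavnov and Terras [11, 12], building on [10]. They computed the large-$L$ particle-hole form factors of the periodic chain, and summed exactly over the states that collapse onto the Fermi points. The restriction to these states is an assumption there. A proof has to overcome three difficulties.

1. Any fixed energy window contains a diverging number of states, which might have complex Bethe roots. We show that the quench changes the transfer matrix eigenvalue only by a factor bounded in mean square. With an energy inequality, this excludes complex roots near the threshold.
2. The finite-size exponent of an overlap depends on the excited state. At energy $\omega$, freezing it changes individual terms by factors $L^{O(\omega)}$. We prove a summation formula that allows this dependence, using the coherence of the $z$-measures on partitions [19].
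3. The amplitude contains Fredholm determinants that could vanish. We exclude this with the FKG inequality.

We also adapt several known ideas: the fixed-point construction of real Bethe roots [13], the positivity of the dressed energy in the complex plane [14], the pairing of close roots [15], and the linear system for scalar products [18].

Section 2 recalls the Bethe Ansatz and constructs the particle-hole states. Section 3 shows that they carry all the weight near the threshold. We compute their overlaps in section 4 and sum them in section 5. The final theorem is stated in section 6. Appendix A treats the linear integral equations.

## 2 The open XXZ chain at non-zero magnetisation

We consider
$$H(h)=\sum_{j=1}^{L-1}\big[\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta(\sigma_j^z\sigma_{j+1}^z-1)\big]+h\,\sigma_1^z+h^+\sigma_L^z \tag{1}$$
in the sector with $N$ down spins. The quench changes $h$ from $h_1$ to $h_2$, and subscripts $1,2$ refer to these two values. Throughout,
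$$\Delta>0,\qquad N=DL+O(1),\quad 0<D<\tfrac12,\qquad h_1,h_2,h^+<\Delta+1,\quad h_1\ne h_2 . \tag{2}$$
Constants may depend on these parameters.

Write $\Delta=\cosh\zeta$, with $\zeta\ge0$ or $\zeta=i\gamma$, $0<\gamma<\pi/2$. We divide the rapidities of [1] by $\zeta$ and put
$$\mathsf s(u)=\frac{\sin\zeta u}{\zeta},\qquad x(u)=\mathsf s(u)^2 .$$
All algebraic formulas are then analytic in $\zeta^2$. Let $\varpi=\pi/2\gamma$ if $\Delta<1$, and $\varpi=\infty$ otherwise. Rapidities are taken up to sign and period, so each has a representative with $0\le\operatorname{Im}u\le\varpi$. The set $\mathbb T$ of real rapidities is $\mathbb R$ if $\Delta\le1$ and the circle $\mathbb R/(\pi/\zeta)\mathbb Z$ if $\Delta>1$. A polynomial means a polynomial in $x$, and $Q_X(u)=\prod_{v\in X}(x(u)-x(v))$.

### 2.1 Algebraic Bethe Ansatz

Define
$$\kappa_h=\mathsf s'+ib_h\mathsf s,\qquad b_h=\zeta\coth\tfrac\zeta2\;\frac{1-\Delta+h}{1+\Delta-h},\qquad a_h(u)=\kappa_{h^+}(u)\kappa_h(u)\frac{\mathsf s(2u-i)}{\mathsf s(2u)},$$
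$$(\mathcal D_hQ)(u)=\mathsf s(u-\tfrac i2)^{2L}a_h(u)\,Q(u+i)+\mathsf s(u+\tfrac i2)^{2L}a_h(-u)\,Q(u-i). \tag{3}$$

We use the following facts from [16]; see also [1, section 2]. The transfer matrix $T_h(u)$ is a polynomial whose coefficients are commuting real symmetric matrices. The matrix $T_h(i/2)$ is a non-zero scalar, and
$$H(h)=\mathsf s(i)\,T_h'(i/2)/T_h(i/2)+\Delta^{-1}-2L\Delta . \tag{4}$$
The Bethe vectors $|X\rangle=\prod_{u\in X}[\mathcal B(u)/\mathsf s(2u-i)]\,|0\rangle$ do not depend on $h$. Their components are real symmetric polynomials, and $\langle X|$ denotes the transpose. For $X=\{u_0,\dots,u_N\}$ and $w(u)=\mathsf s(2u+i)\mathsf s(2u-i)$,
$$T_h(u_0)|X\setminus u_0\rangle=\sum_{j=0}^N\frac{w(u_0)}{w(u_j)}\,\frac{(\mathcal D_hQ_{X\setminus u_0})(u_j)}{Q_{X\setminus u_j}(u_j)}\,|X\setminus u_j\rangle . \tag{5}$$

Define odd functions $p,\theta,g_h$ by
$$e^{ip(u)}=\frac{\mathsf s(i/2-u)}{\mathsf s(i/2+u)},\qquad e^{i\theta(u)}=\frac{\mathsf s(i-u)}{\mathsf s(i+u)},\qquad e^{ig_h(u)}=\frac{\kappa_h(u)}{\kappa_h(-u)} .$$
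Put $K=\theta'/2\pi$, $K^-(u,v)=K(u-v)-K(u+v)$, and $\mathsf e=-c_0p'$ with $c_0=2\sinh\zeta/\zeta$.

A set $\nu$ is *on-shell* if $\mathcal D_hQ_\nu=\tau_\nu Q_\nu$ for a polynomial $\tau_\nu$. For distinct roots, (5) gives $T_h|\nu\rangle=\tau_\nu|\nu\rangle$. By (4), the energy attached to $\tau_\nu$ is $h+h^++\sum_j\mathsf e(\nu_j)$ whenever $Q_\nu(i/2)\neq0$. The counting function
$$2\pi\xi_\nu(u)=2Lp(u)+g_h(u)+g_{h^+}(u)+\theta(2u)-\sum_j\big[\theta(u-\nu_j)+\theta(u+\nu_j)\big] \tag{6}$$
satisfies
$$(\mathcal D_hQ_\nu)(u)=\mathsf s(u+\tfrac i2)^{2L}a_h(-u)\,Q_\nu(u-i)\,\big(1-e^{2\pi i\xi_\nu(u)}\big). \tag{7}$$

### 2.2 Scalar products

Let $\mu$ be on-shell for the field $h$, with $N$ distinct roots in the open positive half of $\mathbb T$. The open-chain Slavnov formula [17] states that, for $X=\{u_1,\dots,u_N\}$,
$$\langle\mu|X\rangle=C\,\frac{\det\big[((\mathcal D_h-\tau_\mu)R_j)(u_k)/w(u_k)\big]}{\prod_{j<k}(x(u_j)-x(u_k))} . \tag{8}$$
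Here $(R_j)$ is any basis of the polynomials of degree less than $N$, and $C\ne0$ depends only on $\mu$ and on the basis. The form given in [1] is the case $R_j=Q_{\mu\setminus\mu_j}$.

Let $\lambda$ be a second such set, on-shell for a field $h'$. Take $X=\lambda$ and $R_j=Q_{\lambda\setminus\lambda_j}$. The change of basis produces a second Vandermonde determinant. Using (7) and its derivative at $\lambda_k$, we get
$$\langle\mu|\lambda\rangle=C_\mu\prod_k\frac{\tau_\mu(\lambda_k)}{w(\lambda_k)}\;d(\mu,\lambda),\qquad d(\mu,\lambda)=\det\Big[\delta_{jk}+\frac{\tau_\lambda(\lambda_k)}{\tau_\mu(\lambda_k)}\frac{K_\kappa(\lambda_k,\lambda_j)}{\xi_\lambda'(\lambda_k)}\Big], \tag{9}$$
where $C_\mu\ne0$, $\kappa=\kappa_h/\kappa_{h'}$ and
$$K_\kappa(u,v)=\frac{\mathsf s(2u)}{2\pi i}\Big[\frac{\kappa(-u)}{x(u-i)-x(v)}-\frac{\kappa(u)}{x(u+i)-x(v)}\Big].$$
For $\kappa=1$ this kernel is $\mathsf s(2u)K^-(u,v)/\mathsf s(2v)$, and (9) with $\lambda=\mu$ is Gaudin's formula.

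### 2.3 The ground state and its particle-hole excitations

Let $I=[-u_F,u_F]$ and $(K_If)(u)=\int_IK(u-v)f(v)\,dv$. This operator has norm less than one on $C(I)$. Define the density, the dressed energy and the shift function by
$$\rho+K_I\rho=\frac{p'}\pi,\qquad \varepsilon+K_I\varepsilon=B+\mathsf e,\qquad F_0+K_IF_0=\frac{g_1-g_2}{2\pi} . \tag{10}$$
The constants $u_F$ and $B$ are fixed by $\int_0^{u_F}\rho=D$ and $\varepsilon(u_F)=0$. Equations (10) also define the three functions off $I$, with cuts on $I\pm i$. We put
$$\delta=F_0(u_F),\qquad \alpha=\delta^2,\qquad v_F=\frac{\varepsilon'(u_F)}{\pi\rho(u_F)} . \tag{11}$$
The following properties are proved in appendix A.

**Lemma 1.**

(i) The endpoint $u_F$ exists, is unique, and is continuous in $\Delta\in[0,\infty)$. Moreover $\rho>0$ on $\mathbb T$.

(ii) $B>0$, and $\varepsilon'>0$ on the open positive half of $\mathbb T$. There is $c_1>0$ such that, off the cut $I+i$ and the pole $i/2$,
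$$\operatorname{Re}\varepsilon(u)\ge c_1\quad(\tfrac12\le\operatorname{Im}u\le\varpi),\qquad \operatorname{Re}[\varepsilon(u)+\varepsilon(i-u)]\ge c_1\quad(0<\operatorname{Im}u<1). \tag{12}$$
If $\Delta>1$, then also $\operatorname{Re}\varepsilon>0$ on the line $\operatorname{Re}u=\pi/2\zeta$.

(iii) The function
$$\ell(u)=2\log\Big|\frac{\mathsf s(u-i/2)}{\mathsf s(u+i/2)}\Big|+\int_I\rho(v)\log\Big|\frac{\mathsf s(u-v+i)}{\mathsf s(u-v-i)}\Big|\,dv$$
is negative for $0<\operatorname{Im}u\le1$.

(iv) $0<|F_0|<1$ on $(0,u_F]$, and $F_0'(0)\ne0$.

Let $I_r$ be the complex $r$-neighbourhood of $I$. We fix $r$ so small that the functions in (6) are holomorphic for $u,\nu_j\in I_{4r}$, that $\operatorname{Re}\rho>0$ on $I_{4r}$, and that $\ell<0$ on $I_{4r}+i$. We also require $I_{4r}+i$ and $I_{4r}+2i$ to be disjoint from $I_{4r}$ modulo periods. Put $\xi_\infty(u)=\int_0^u\rho$.

Let $Y$ be a Young diagram with rows $Y_1\ge\dots\ge Y_N\ge0$. A *real state with diagram $Y$* is an on-shell set $\nu\subset(0,u_F+2r)$ such that
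$$\xi_\nu(\nu_j)=n_j:=j+Y_{N+1-j},\qquad \xi_\nu-L\xi_\infty=O(1)\ \text{ on } I_{3r}.$$

**Proposition 2.** Let $\eta_0>0$ be small and $L$ large. For each $Y$ with $|Y|\le\eta_0L$ there is a real state with diagram $Y$, with the $O(1)$ bound uniform in $Y$. It is the only solution with these quantum numbers for which $\xi_\nu/L$ is within a fixed small distance of $\xi_\infty$ on $I_{3r}$. Its Bethe vector is non-zero. For $Y=\emptyset$ it is the ground state.

*Proof.* We work in the Banach space of bounded odd holomorphic functions on $I_{3r}$. The function $\chi=\xi_\nu/L$ must solve
$$\chi-\frac p\pi-\frac{g_h+g_{h^+}+\theta(2\,\cdot)}{2\pi L}+\frac1{2\pi L}\sum_{j,\pm}\theta\big(\cdot\pm\chi^{-1}(n_j/L)\big)=0 .$$
On a small ball around $\xi_\infty$, the left side is holomorphic in $\chi$. Removing a box from $Y$ changes it by $O(L^{-2})$, and for $Y=\emptyset$ the sum is a Riemann sum. The left side is therefore within $O(1/L)$ of
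$$\chi-\frac p\pi+\frac1{2\pi}\int_{-D}^D\theta\big(\cdot-\chi^{-1}(t)\big)\,dt .$$
This map vanishes at $\xi_\infty$, where its derivative is the invertible operator $1+K_I$. The contraction principle gives a unique zero in a smaller ball, at distance $O(1/L)$ from $\xi_\infty$. By uniqueness it is real on the real axis.

The matrix $K^-(\nu_j,\nu_k)/\xi_\nu'(\nu_k)$ has $\ell^\infty$ norm less than one for large $L$. So $\langle\nu|\nu\rangle\ne0$ by (9).

The construction is uniform and continuous along the path that first moves both fields to $0$ and then moves $\Delta$ to $0$. At the end of this path, $Y=\emptyset$ gives $p(\nu_j)=\pi j/(L+1)$, the free-fermion ground state. After a rotation of every second spin, the Perron–Frobenius theorem shows that the ground state is simple along the whole path. Its normalised overlap with the Bethe vector is continuous and has modulus $0$ or $1$, so it has modulus $1$ throughout. ∎

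From now on $\lambda$ is the ground state of $H_1$. Let $\mu$ be a real state of $H_2$ with diagram $Y$, and let $F=\xi_\lambda-\xi_\mu$. Denote by $c=c(\square)$ the content of a box, that is, its column minus its row. Put $u_\square=\xi_\infty^{-1}(D+c/L)$.

Adding a box moves one quantum number from $N+c$ to $N+c+1$. Moreover $\xi_\mu^{-1}(j)-\lambda_j=F(\lambda_j)/\xi_\lambda'(\lambda_j)+O(L^{-2})$. Hence, for smooth $f$,
$$\sum_j\big[f(\mu_j)-f(\lambda_j)\big]=\int_0^{u_F}f'F+\frac1L\sum_{\square\in Y}\frac{f'(u_\square)}{\rho(u_\square)}+O\Big(\frac1L+\frac{|Y|}{L^2}\Big). \tag{13}$$
Applying this to (6) gives, uniformly near $I$,
$$F=F_0+\frac1L\sum_{\square\in Y}\phi(\cdot,u_\square)+O\Big(\frac1L+\frac{|Y|}{L^2}\Big),\qquad (1+K_I)\phi(\cdot,v)=-\frac{K^-(\cdot,v)}{\rho(v)} . \tag{14}$$
Now take $f=\mathsf e$. Since $K_I$ is symmetric and $\varepsilon'+K_I\varepsilon'=\mathsf e'$, the energy $E_Y$ of $\mu$ satisfies
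$$E_Y-E_2=\frac1L\sum_{\square\in Y}\frac{\varepsilon'(u_\square)}{\rho(u_\square)}+O\Big(\frac1L+\frac{|Y|}{L^2}\Big). \tag{15}$$
Formula (13) also shows that $E_2-E_1$ converges as $L\to\infty$.

### 2.4 The boundary quench

Let $\psi_1,\psi_2$ be the normalised ground states. We give a joint eigenspace of $T_2$, with orthogonal projection $\Pi$, the *weight* $\|\Pi\psi_1\|^2$. The eigenvalue $\tau$ and the energy $E$ then become random variables. We denote the law of $E-E_2$ by $\mathcal P_L$, so that
$$\mathcal G_L(t)=\langle\psi_1|e^{-it(H_2-E_2)}|\psi_1\rangle=\int e^{-it\omega}\,d\mathcal P_L(\omega). \tag{16}$$
For the real state $\mu$ of $H_2$ with diagram $Y$, we put
$$S(Y)=\frac{\langle\lambda|\mu\rangle\langle\mu|\lambda\rangle}{\langle\lambda|\lambda\rangle\langle\mu|\mu\rangle}.$$

## 3 The states populated by the quench

### 3.1 Existence of a Baxter polynomial

We do not need the completeness of the Bethe Ansatz. The linear system of [18] gives a substitute.

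**Lemma 3.** If $\tau$ has non-zero weight, there is a real polynomial $Q\neq0$ of degree at most $N$ with $\mathcal D_2Q=\tau Q$. Different states of Proposition 2 have different eigenvalues, and their weights are the numbers $S(Y)$.

*Proof.* The polynomial $f(X)=\langle\Pi\psi_1|X\rangle$ does not vanish at $X=\lambda$. Take $X=\{u_0,\dots,u_N\}$ and apply (5) with each $u_k$ in the role of $u_0$. The polynomials $Q_{X\setminus u_k}$ form a basis of the polynomials of degree at most $N$, so
$$\sum_{j=0}^N\frac{f(X\setminus u_j)}{w(u_j)\,Q_{X\setminus u_j}(u_j)}\,\big((\mathcal D_2-\tau)R\big)(u_j)=0\qquad\text{whenever }\deg R\le N. \tag{17}$$
If $\mathcal D_2-\tau$ were injective on this space, (17) would force $f=0$ at generic points. It therefore has a kernel, and this kernel is stable under complex conjugation.

Suppose that $\tau=\tau_\mu$ for a real state $\mu$. By (8) and $\langle\mu|\mu\rangle\ne0$, the operator is injective in degree less than $N$. Its kernel is thus spanned by $Q_\mu$, so $\tau$ determines $\mu$. For generic $X$, (17) now fixes the numbers $f(X\setminus u_j)$ up to a common factor. The function $\langle\mu|\cdot\rangle$ solves the same system. So $f/\langle\mu|\cdot\rangle$ is unchanged when any one argument is changed, and is constant. Comparing its values at $\lambda$ and $\mu$ gives $\|\Pi\psi_1\|^2=S(Y)$. ∎

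### 3.2 Moments of the transfer matrix

Put
$$\Omega=\{0<\operatorname{Im}u<1\}\cup\big((I_{2r}\setminus I)+i\big),$$
$$\Lambda(u)=\mathsf s(u+\tfrac i2)^{2L}Q_\lambda(u-i),\qquad \mathfrak b(u)=\frac{\Lambda(-u)}{\Lambda(u)},\qquad \mathsf t=\frac{\tau\, Q_\lambda}{\Lambda}.$$
Since $L^{-1}\log|\mathfrak b|\to\ell<0$, the function $\mathfrak b$ tends to $0$ locally uniformly on $\Omega$.

**Proposition 4.** For every $n$, the moment $\mathbb E[\mathsf t(u_1)\cdots\mathsf t(u_n)]$ converges locally uniformly on $\Omega^n$ as $L\to\infty$.

*Proof.* For a rational function $R$ of $x$,
$$\mathcal D_h(Q_\lambda R)(u)=\Lambda(u)\big[a_h(-u)R(u-i)+a_h(u)\mathfrak b(u)R(u+i)\big]. \tag{18}$$
Let $H_j=((\mathcal D_1-\tau_\lambda)Q_{\lambda\setminus\lambda_j})/(w\Lambda)$, and define $\chi_k(u)$ by $\sum_kH_j(\lambda_k)\chi_k(u)=H_j(u)$. As in (9), the substitution
$$\chi_k=\frac{w(\lambda_k)\,\tilde\chi_k}{2\pi i\,a_1(-\lambda_k)\,\xi_\lambda'(\lambda_k)}$$
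turns this system into
$$\tilde\chi_j+\sum_k\frac{K^-(\lambda_j,\lambda_k)}{\xi'_\lambda(\lambda_k)}\,\tilde\chi_k=\mathsf s(2\lambda_j)H_j(u).$$
By (18), for $u\in\Omega$ the right side is a fixed continuous function of $\lambda_j$, up to $o(1)$. The sum is a discretisation of $K_I$ and is a uniform contraction. Hence $L\chi_j(u)$ is also a fixed continuous function of $\lambda_j$, up to $o(1)$.

Now apply (5) $n$ times to $|\lambda\rangle$. Step $k$ adds $u_k$ and removes an element $v_k$, which is either a root $\lambda_j$ or one of $u_1,\dots,u_k$. Put $R_k=\prod_{l\le k}(x-x(u_l))/(x-x(v_l))$, and evaluate the final scalar product by (8). All Vandermonde determinants and all factors $\Lambda$ cancel. The moment becomes
$$\sum_{v_1,\dots,v_n}\pm\det\big[\chi_j(u_l)\big]\prod_{k=1}^n\frac{w(u_k)}{w(v_k)}\,\frac{a_2(-v_k)R_{k-1}(v_k-i)+a_2(v_k)\mathfrak b(v_k)R_{k-1}(v_k+i)}{R_{k-1}(u_k)} . \tag{19}$$
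In the determinant, $j$ runs over the removed roots and $l$ over the surviving points $u_l$.

At a root we have $\mathfrak b(\lambda_j)=-a_1(-\lambda_j)/a_1(\lambda_j)$. The corresponding factor in (19) is then a function of $\lambda_j$ that does not depend on $L$, and its apparent pole at $\lambda_j=0$ cancels. No denominator involving a root vanishes on $\Omega^n$. A term in which $m$ roots are removed carries the factor $L^{-m}$ from the determinant. So (19) is a finite sum of multiple Riemann sums.

These sums converge locally uniformly off the fixed hypersurfaces where a denominator involving only the $u_l$ vanishes. The moment is holomorphic, so the maximum principle extends the convergence across these hypersurfaces. ∎

This has two consequences. First, $\overline{\mathsf t(u)}=\mathsf t(-\bar u)$. The case $n=2$ and the mean value inequality therefore show that $\mathbb E\sup_{\mathcal K}|\mathsf t|^2$ stays bounded for each compact $\mathcal K\subset\Omega$.

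Second, by (4), $E-E_1$ is an affine function of $\mathsf t'(i/2)$ with coefficients independent of $L$. So all its moments converge. They are bounded by $C^nn!$. Indeed $(H_2-E_1)^n\psi_1=O_n\psi_1$, where $O_0=1$ and
$$O_{n+1}=[H_1,O_n]+(h_2-h_1)\sigma_1^zO_n ,$$
and $O_n$ acts only on the first $n$ sites. The moment problem is thus determinate, and **$\mathcal P_L$ converges weakly to a probability measure $\mathcal P$.**

### 3.3 Exclusion of complex roots

**Proposition 5.** For each small $\eta_0$ there is $\omega_0>0$ with the following property. Consider the eigenvalues with $E-E_2\le\omega_0$ that do not belong to a real state with $|Y|\le\eta_0L$. Their total weight tends to zero as $L\to\infty$.

*Proof.* Suppose that this weight stays bounded below along a subsequence. Apply Chebyshev's inequality on an exhausting sequence of compact subsets of $\Omega$. We can then choose one such eigenvalue $\tau$ for each $L$, in such a way that the functions $\mathsf t$ are locally bounded on $\Omega$. We show that $\tau$ belongs to a real state with $|Y|\le\eta_0L$ for large $L$, which is a contradiction.

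Let $Q$ be given by Lemma 3. Let $\nu$ be its $N$ roots, counting roots at $x=\infty$ if $\deg Q<N$. Let $\mu^0$ be the ground state of $H_2$, and put $\varphi_L=Q/Q_{\mu^0}$. In this proof we define $\mathsf t_L$ and $\mathfrak b$ with $\mu^0$ in place of $\lambda$. By (13), $\mathsf t_L$ is still locally bounded and $\mathfrak b$ still tends to zero.

*Step 1: compactness.* The equation $\mathcal D_2Q=\tau Q$ reads
$$\mathsf t_L(u)\varphi_L(u)=a_2(-u)\varphi_L(u-i)+a_2(u)\mathfrak b(u)\varphi_L(u+i). \tag{20}$$
Normalise $Q$ by $\max_{\partial I_r}|\varphi_L|=1$. The maximum principle on the $x$-sphere gives $|\varphi_L|\le1$ outside $I_r$.

Take $u-i\in\partial I_{r'}$, where $r'<r$ is chosen so that $a_2(-u)\neq0$ on this curve. Both $u$ and $u+i$ lie outside $I_r$, so (20) bounds $\varphi_L$ on $\partial I_{r'}$. Along a subsequence, therefore, $\varphi_L\to\varphi\not\equiv0$ locally uniformly on the $x$-sphere minus $x(I)$, and $\mathsf t_L\to\mathsf t$ on $\Omega$. In the limit,
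$$\mathsf t(u)\varphi(u)=a_2(-u)\,\varphi(i-u). \tag{21}$$

By (21), a zero $u$ of $\varphi$ in the strip $0<\operatorname{Im}u<1$ has multiplicity at most that of $i-u$, unless $a_2(-u)=0$. These zeros cannot accumulate at $I$, because $\varphi$ is holomorphic near $I+i$. So they are finite in number. They split into pairs $\{u,i-u\}$, fixed points of $u\mapsto i-u$, and single zeros at which $a_2(-u)=0$.

Since $b_h>-\zeta\coth(\zeta/2)$, a zero of $a_2(-u)$ in the strip has $\operatorname{Im}u>1/2$ or, if $\Delta>1$, lies on $\operatorname{Re}u=\pi/2\zeta$. By Lemma 1, $\operatorname{Re}\varepsilon>0$ at these finitely many points. Let $c_2>0$ be the minimum of these values, of $c_1/2$ and of $B$. It does not depend on the sequence.

*Step 2: an energy inequality.* Choose $\beta>0$ so small that $\varphi$ has no zero with $0<\operatorname{Im}u\le\beta$ or $1-\beta\le\operatorname{Im}u<1$, and that
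$$U=\{|\operatorname{Im}u|<\beta,\ \operatorname{Re}\varepsilon(u)<0\}$$
is a curvilinear rectangle in $I_r$, with lateral sides through $\pm u_F$. Let $U^+$ be its upper half. With $\partial_n$ the outward normal derivative, define
$$\mathcal L[f]=\frac1{2\pi}\int_{\partial U\cap\{\operatorname{Im}u>0\}}\big(\operatorname{Re}\varepsilon\;\partial_nf-f\,\partial_n\operatorname{Re}\varepsilon\big)\,|du| .$$

Put $\mathfrak a=e^{2\pi i\xi_{\mu^0}}$ and $\mathcal W(u)=\varphi_L(u-i)-\mathfrak a(u)\varphi_L(u+i)$. By (20), each root $\pm\nu_j\in U$ is a zero of $\mathcal W(u)/u$, with at least the same multiplicity. The zeros of $1-\mathfrak a$ in $U$ are $0$ and the points $\pm\mu^0_j$, up to boundedly many points at which $\varepsilon=O(1/L)$. The function $|\mathcal W/(1-\mathfrak a)|$ is invariant under complex conjugation. Since $\operatorname{Re}\varepsilon<0$ in $U$, Green's formula gives the first inequality in
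$$\sum_{\nu_j\in U}\operatorname{Re}\varepsilon(\nu_j)-\sum_j\varepsilon(\mu_j^0)\ \ge\ \mathcal L\Big[\log\Big|\frac{\mathcal W}{1-\mathfrak a}\Big|\Big]-o(1)\ \ge\ \mathcal L\big[\log|\varphi_L(\cdot-i)|\big]-o(1). \tag{22}$$

For the second inequality, note that $|\mathfrak a|\le e^{-CL\operatorname{Im}u}$ on the contour, with $C>0$. On the top side the integrands converge uniformly. On the lateral sides $\operatorname{Re}\varepsilon=0$ and $\partial_n\operatorname{Re}\varepsilon>0$, so only an upper bound on $\log|\mathcal W|$ is needed. Fatou's lemma provides it, because $\mathcal W$ is bounded there and tends to $\varphi(\cdot-i)$. Finally, $\log|1-\mathfrak a|\to0$ and $\log|\varphi_L(\cdot-i)|\to\log|\varphi(\cdot-i)|$ in $L^1$ on these sides.

The last member of (22) is a sum over roots. Green's formula on $U^+$ gives
$$\mathcal L\big[\log|x(\cdot-i)-x(v)|\big]=\hat\varepsilon(v)-B-\operatorname{Re}\mathsf e(v),$$
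where
$$\hat\varepsilon(v)=\operatorname{Re}\varepsilon(v)+\mathbf 1_{U^+}(i-v)\operatorname{Re}\varepsilon(i-v).$$
The left side is continuous across $I+i$ and vanishes at $x(v)=\infty$, which defines $\hat\varepsilon$ at these points. Both sets have $N$ roots, so $B$ cancels and (22) becomes
$$\sum_j\operatorname{Re}\mathsf e(\nu_j)-\sum_j\mathsf e(\mu_j^0)\ \ge\ \sum_{\nu_j\notin U}\hat\varepsilon(\nu_j)-o(1). \tag{23}$$

The left side of (23) is $E-E_2$. Roots tending to the pole $i/2$ need a small modification. By (4) and (21),
$$E-E_2\longrightarrow\mathsf s(i)\,\partial_u\log\frac{\varphi(i-u)}{\varphi(u)}\Big|_{u=i/2}.$$
A factor $x-x(i/2)$ of $\varphi$ contributes $-2\Delta$ to this limit, which is the value of $\frac12[\mathsf e(u)+\mathsf e(i-u)]$ at $i/2$. For these roots we replace $\mathsf e$ by this symmetrised function on both sides of (23). The left side is then $E-E_2+o(1)$.

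*Step 3: each complex root costs energy.* Away from $I$, the roots $\nu_j$ converge with multiplicity to the zeros of $\varphi$. Their contributions to the right side of (23) are as follows.

- A root outside $U$ with $|\operatorname{Im}\nu_j|<\beta$ contributes $\operatorname{Re}\varepsilon(\nu_j)\ge0$.
- A root tending to $x=\infty$ contributes $B+o(1)$.
- A root whose limit has imaginary part at least $1$ contributes at least $c_1$, by (12).
- The roots with limits in the strip $0<\operatorname{Im}u<1$ contribute on average at least $c_2-o(1)$, by (12) and the splitting found in Step 1.

Choose $\omega_0<\min(c_2,\varepsilon(u_F+r))$. Then every zero of $\varphi$ is real and lies in $I_r$. So for large $L$, all $N$ roots of $Q$ lie in $I_{2r}$.

*Step 4: conclusion.* The function
$$\xi_\nu-\xi_{\mu^0}=\frac1{2\pi i}\log\frac{\varphi_L(u+i)}{\varphi_L(u-i)}$$
is now bounded on $I_{3r}$. So $\xi_\nu$ is injective on $I_{2r}$, and it is real on the real axis. By (7), the zeros of $\mathcal D_2Q$ in $I_{2r}$ are simple, real and non-zero. Hence $\nu$ is a real state with some diagram $Y$.

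At least half of the boxes of $Y$ have $c\ge-N/2$, and $\varepsilon'/\rho$ is bounded below at the corresponding points $u_\square$. So (15) gives $|Y|\le(C\omega_0+o(1))L$, with $C$ independent of the sequence. For small $\omega_0$ this is less than $\eta_0L$, and Proposition 2 identifies the state. ∎

## 4 Overlaps with the particle-hole states

Let $\mu$ be the real state of $H_2$ with diagram $Y$. Put $n=|Y|$ and $\eta=n/L\le\eta_0$. All estimates in this section are uniform in $Y$. By (14), $F=F_0+O(\eta+1/L)$ near $I$. By Lemma 1(iv), for small $\eta_0$ the only zero of $\sin\pi F$ near $I$ is a simple zero at the origin.

### 4.1 Cauchy determinant representation

Put $\varphi=Q_\mu/Q_\lambda$, $\kappa=\kappa_2/\kappa_1$ and $\mathsf g(u)=\kappa(-u)\varphi(u-i)e^{-i\pi F(u)}$. By (6), $\mathsf g$ is even. Equation (7) gives
$$\frac{\tau_\mu(\lambda_k)}{\tau_\lambda(\lambda_k)}=-\frac{\mathsf g(\lambda_k)\sin\pi F(\lambda_k)}{\pi\,\xi_\lambda'(\lambda_k)\operatorname{Res}_{\lambda_k}\varphi},$$
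and the same formula with the two states exchanged. Inserting these into (9), we obtain
$$S(Y)=\mathcal C(Y)\,\prod_k\frac{\mathsf g(\lambda_k)}{\mathsf g(\mu_k)}\;\frac{d(\mu,\lambda)\,d(\lambda,\mu)}{d(\lambda,\lambda)\,d(\mu,\mu)}, \tag{24}$$
$$\mathcal C(Y)=\prod_k\frac{\sin\pi F(\lambda_k)\sin\pi F(\mu_k)\,\mathsf s(2\lambda_k)\mathsf s(2\mu_k)}{\pi^2\,\xi_\lambda'(\lambda_k)\,\xi_\mu'(\mu_k)}\ {\det}^2\Big[\frac1{x(\lambda_j)-x(\mu_k)}\Big]. \tag{25}$$

By (13), at a fixed distance from the roots we have $\varphi=\varphi_0+O(\eta+1/L)$, where
$$\varphi_0(u)=\exp\int_0^{u_F}F_0(v)\,\partial_v\log\big(x(u)-x(v)\big)\,dv .$$
With the same accuracy, $\mathsf g$ equals $\mathsf g_0(u)=|\kappa(u)\varphi_0(u+i)|$ on $I$, and the product over $k$ in (24) equals $\exp(-\int_0^{u_F}F_0\,\mathsf g_0'/\mathsf g_0)$. The two Gaudin determinants equal $\det(1+K^-)+O(1/L)$, a non-zero Fredholm determinant on $[0,u_F]$.

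The kernel $K_\kappa(u,v)$ is even in each variable and vanishes at $u=0$. Taking residues term by term, we see that $d(\mu,\lambda)$ is the Fredholm determinant of the kernel
$$-\frac{\varphi(u)\,K_\kappa(u,v)}{4i\,\mathsf g(u)\sin\pi F(u)}$$
on a fixed small contour around $I$. By Hadamard's inequality, replacing $\varphi,\mathsf g,F$ by $\varphi_0,\mathsf g_0,F_0$ changes it by $O(\eta+1/L)$.

We then collapse the contour, using $\varphi_0(v\pm i0)=|\varphi_0(v+i0)|e^{\pm i\pi F_0(v)}$. The endpoint singularities are integrable because $|\delta|<1$. With $\mathsf m(u)=|\varphi_0(u+i0)|/\mathsf g_0(u)$, we find
$$d(\mu,\lambda)\,d(\lambda,\mu)=\mathcal F+O(\eta+1/L),\qquad \mathcal F=\det(1+\mathsf mK_\kappa)\,\det(1+\mathsf m^{-1}K_{1/\kappa}), \tag{26}$$
where both determinants are taken on $[0,u_F]$.

The contour form shows that $\mathcal F$ is real-analytic in each field for $h_1\ne h_2$. As $h_2-h_1\to0$ we have $\mathsf m^{\pm1}\to1$ in $L^1$, so that $\mathcal F\to\det^2(1+K^-)\ne0$.

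### 4.2 Large-size behaviour of the Cauchy determinant

Define
$$W_s(Y)=\prod_{\square\in Y}\frac{(s+c)^2}{\operatorname{hook}(\square)^2},\qquad \Phi(Y)=\frac1n\sum_{\square\in Y}\log\frac{n}{1+|c|}\in[0,\log n], \tag{27}$$
with $\Phi(\emptyset)=0$.

**Lemma 6.** With $s=F(\lambda_N)$,
$$\mathcal C(Y)=\mathcal C_0\,L^{-s^2}W_s(Y)\,\exp O\Big(\eta\log\frac1\eta+\eta\,\Phi(Y)+\frac{\log L}L\Big). \tag{28}$$
In terms of the Barnes function $G$ and $x_F=x(u_F)$, the constant is
$$\mathcal C_0=\frac{G(1+\delta)G(1-\delta)}{\rho(u_F)^{\alpha}}\exp\int_0^{u_F}\!\!\int_0^{u_F}F_0'(u)F_0'(v)\log\frac{\mathsf s(2u_F)\,|x(u)-x(v)|}{(x_F-x(u))(x_F-x(v))}\,du\,dv . \tag{29}$$

*Proof.* We use the coordinate $y=\xi_\mu(u)$. The root $\lambda_j$ has coordinate $y_j=j-f_j$, where $f_j=F(\lambda_j)$. Let $\nu_k=\xi_\mu^{-1}(k)$. Let $\mathcal C^\circ$ be (25) with the points $\mu_k$ replaced by $\nu_k$, the functions $F,\xi_\lambda,\xi_\mu$ being left unchanged.

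*The ratio $\mathcal C(Y)/\mathcal C^\circ$.* If $(\alpha_a|\beta_a)$ are the Frobenius coordinates of $Y$, the particles sit at $\mathsf p_a=N+1+\alpha_a$ and the holes at $\mathsf h_a=N-\beta_a$. Note that $\sum_a(\mathsf p_a-\mathsf h_a)=n$. View $x$ and $\varphi^\circ=Q_\nu/Q_\lambda$ as functions of $y$. By Cauchy's formula, the ratio of the two determinants is
$$\pm\det\Big[\frac1{x(\mathsf p_a)-x(\mathsf h_b)}\Big]\prod_a\frac{\varphi^\circ(\mathsf p_a)}{\partial_x\varphi^\circ(\mathsf h_a)} .$$

A factor whose logarithmic derivative in $y$ is $O(1/L)$ contributes $e^{O(\eta)}$ to such a product. This applies to the prefactors in (25). It also allows us to replace $x$ by $y$ in the last determinant and derivative, because $(x(y)-x(y'))/(y-y')$ is smooth on the scale $L$. Up to one more factor of this kind, $\varphi^\circ(y)$ equals
$$\frac{\Gamma(y-N+s)}{\Gamma(y-N)}\;\Xi(y),\qquad \Xi(y)=\prod_{j=1}^N\frac{y-j+s}{y-j+f_j}.$$
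The Gamma functions give
$${\det}^2\Big[\frac1{\alpha_a+\beta_b+1}\Big]\prod_a\Big(\frac{\Gamma(\alpha_a+1+s)}{\Gamma(s-\beta_a)\,\alpha_a!\,\beta_a!}\Big)^2=W_s(Y),$$
by Frobenius' formula for the product of hook lengths.

It remains to estimate $\Xi$. Let $k\neq0$ be an integer with $|k|\le n$, and write $f=f_{N-m}$. We have $s-f=O(m/L)$ and $|k+m+f|\ge C^{-1}(1+|k+m|)$. Expanding the logarithms gives
$$\log\frac{\Xi(N+k)}{\Xi(N)}=-k\sum_{m=0}^{N-1}\frac{q_m}{k+m+f}+O\Big(\frac{|k|}L\Big),\qquad q_m=\frac{s-f}{m+f}=O\Big(\frac1L\Big).$$

The terms with $|k+m|\ge|k|/2$ add up to $O(L^{-1}\log(L/|k|))$. The remaining terms occur only for $k<0$, and there $q_{m+1}-q_m=O(1/(L|k|))$. The two terms $m=|k|\pm l$ together are $O(1/(L|k|)+1/(Ll^2))$, so the remaining terms add up to $O(1/L)$. Hence
$$\log\frac{\Xi(N+k)}{\Xi(N)}=O\Big(\frac{|k|}L\log\frac L{|k|}\Big).$$
The sum of these errors over all particles and holes is at most a constant times
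$$\frac1L\sum_\square\log\frac L{1+|c|}=\eta\log\frac1\eta+\eta\,\Phi(Y).$$

*The factor $\mathcal C^\circ$.* Put $t=\xi_\infty(u)\in[0,D]$ and $f(t)=F_0(u)$. The logarithms quoted below are Riemann sums, accurate to $O(\eta+L^{-1}\log L)$. Near the origin we use $f_j=O(j/L)$.

We first change the variable of the Cauchy determinant from $x$ to $y^2$. This produces a double product with logarithm
$$\iint f(t)f(t')\,\partial_t\partial_{t'}\log\frac{x(t)-x(t')}{t^2-t'^2}\,dt\,dt' .$$
We also extract $\prod_k\sin\pi F(\nu_k)/\sin\pi f_k$ and $\prod_k\xi_\mu'(\lambda_k)/\xi_\lambda'(\lambda_k)$. Their logarithms are $\int_0^\delta\pi z\cot\pi z\,dz$ and $-\delta$. What is left is
$$\prod_k\frac{4k\,y_k\sin^2\pi f_k}{\pi^2}\;{\det}^2\Big[\frac1{y_j^2-k^2}\Big].$$
Let $\mathcal E(z)=(1-z)e^z$. By Cauchy's formula and the product formula for the sine, this equals
$$\prod_{j,k}\Big(1-\frac{f_jf_k}{(y_j+k)(j+y_k)}\Big)\cdot\prod_{j\ne k}\mathcal E\Big(\frac{f_j-f_k}{j-k}\Big)\cdot\prod_j\prod_{m\ge j}\mathcal E\Big(\frac{f_j}m\Big)^2\cdot\prod_j\prod_{m>N-j}\mathcal E\Big(\!-\frac{f_j}m\Big)^2 .$$
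The first three factors have logarithms
$$-\iint\frac{f(t)f(t')}{(t+t')^2},\qquad-\frac12\iint\Big(\frac{f(t)-f(t')}{t-t'}\Big)^2,\qquad-\int\frac{f(t)^2}t .$$
In the fourth factor, we use $2\sum_{m\ge l}\log\mathcal E(-z/m)=-z^2/l+O(l^{-2})$, which may be differentiated in $z$. Its logarithm is therefore $-\int(f^2-\delta^2)/(D-t)\,dt$ plus the logarithm of
$$\prod_{m\ge1}\mathcal E(-s/m)^{2\min(m,N)}=G(1+s)^2(2\pi)^{-s}e^{s}N^{-s^2}\big(1+O(1/N)\big).$$
We add these contributions, use
$$\log\frac{G(1-\delta)}{G(1+\delta)}=\int_0^\delta\pi z\cot\pi z\,dz-\delta\log2\pi ,$$
and integrate by parts. The result is $\mathcal C^\circ=\mathcal C_0L^{-s^2}\exp O(\eta+L^{-1}\log L)$. ∎

Combining (24), (26) and (28), we obtain
$$S(Y)=\big[\mathcal A+O(\eta+1/L)\big]\,L^{-s^2}W_s(Y)\,\exp O\Big(\eta\log\frac1\eta+\eta\,\Phi(Y)+\frac{\log L}L\Big), \tag{30}$$
where
$$\mathcal A=\mathcal C_0\,\exp\Big(-\int_0^{u_F}F_0\,\frac{\mathsf g_0'}{\mathsf g_0}\Big)\,\frac{\det(1+\mathsf mK_\kappa)\,\det(1+\mathsf m^{-1}K_{1/\kappa})}{\det^2(1+K^-)} . \tag{31}$$
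In particular, $S(\emptyset)=L^{-\alpha}\big[\mathcal A+O(L^{-1}\log L)\big]$.

### 4.3 Positivity of the amplitude

**Lemma 7.** $\mathcal A>0$.

*Proof.* Rotate every second spin, so that the ground states have positive components. Let $\mathcal Z(h,h')>0$ be the scalar product of the normalised ground states of $H(h)$ and $H(h')$. We claim that, for $h_1'<h_1$ and $h_2'<h_2$,
$$\mathcal Z(h_1,h_2)\,\mathcal Z(h_1',h_2')\ge\mathcal Z(h_1',h_2)\,\mathcal Z(h_1,h_2'). \tag{32}$$

Apply the even-odd Trotter formula, with step $\epsilon$, to $\langle\sigma|e^{-TH(h)}e^{-TH(h')}|\sigma\rangle$ for a basis state $\sigma$. We obtain a sum over heights $z_j=\sum_{k\le j}\sigma^z_k$. A gate that changes $z_j$ into $z_j'$ has weight
$$A\cdot A^{-(z_{j+1}-z_{j-1})^2/4}\,(\tanh2\epsilon)^{(z_j-z_j')^2/4},\qquad A=e^{2\epsilon\Delta}\cosh2\epsilon\ge1 .$$
Both couplings are ferromagnetic, the boundary terms are linear in the heights, and admissible height functions are closed under minimum and maximum. So the FKG inequality [21] applies, as it does for the six-vertex model [22].

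The mixed derivative $\partial_h\partial_{h'}$ of the logarithm of this sum is the covariance of two sums of heights $z_1$, so it is non-negative. Letting $\epsilon\to0$ and then $T\to\infty$ gives (32).

Clearly $\mathcal A\ge0$. By the last paragraph of section 4.1, the zeros of $\mathcal A$ in each field are isolated. We can therefore choose $h_1',h_2'$ arbitrarily close to $h_1,h_2$ such that the amplitudes at $(h_1',h_2)$ and $(h_1,h_2')$ are non-zero. Since $\alpha$ is continuous in the fields, (32) then gives $S(\emptyset)\ge L^{-\alpha-1/2}$ for large $L$. This is incompatible with $\mathcal A=0$. ∎

## 5 Summation over the particle-hole states

The weights $W_s$ define the $z$-measures of [19]. We use two of their properties. First, for complex $s$,
$$\sum_{|Y|=n}|W_s(Y)|=\frac{(|s|^2)_n}{n!}, \tag{33}$$
where $(z)_n=z(z+1)\cdots(z+n-1)$. So $M_s(Y)=n!\,W_s(Y)/(s^2)_n$ is a probability measure on diagrams of size $n$ for real $s\ne0$.

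Second, these measures are coherent. Given $Y$, choose a uniform standard tableau of shape $Y$, and let $Y^{(m)}$ be the shape occupied by $1,\dots,m$. If $Y$ has law $M_s$, then so has $Y^{(m)}$.

For fixed $s$, (33) is the summation used in [12]. In (30), however, $s$ depends on $Y$. We deal with this by reducing the size of $Y$ step by step, since the passage from $Y$ to $Y^{(m)}$ does not involve $s$.

### 5.1 A law of large numbers for contents

For a real function $f$ on $[-1,1]$, put $\|f\|=\sup|f|+\operatorname{Lip}f$ and $\langle f\rangle_Y=n^{-1}\sum_\square f(c/n)$. Let $\mathbb E_Y$ denote the average over tableaux of shape $Y$.

**Lemma 8.** For every $Y$ and every $m\le n$,
$$\mathbb E_Y\big|\langle f\rangle_{Y^{(m)}}-\langle f\rangle_Y\big|\le C\|f\|/\sqrt m .$$

*Proof.* We work in the irreducible representation $Y$ of the symmetric group $\mathfrak S_n$, with the normalised trace and its Hilbert–Schmidt norm. For $j\le m$ put
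$$J_j^m=\frac1m\sum_{k\le m,\ k\ne j}(j\,k).$$
In the basis of tableaux, $J_m^m$ is diagonal with eigenvalue $c_m/m$, where $c_m$ is the content of the box containing $m$ [20]. The element $m^{-1}\sum_{j\le m}f(J_j^m)$ is central in the group algebra of $\mathfrak S_m$. On a tableau it therefore takes the value
$$\gamma_f(Y^{(m)}):=\mathbb E_Y\big[f(c_m/m)\,\big|\,Y^{(m)}\big].$$

The trace of $(j\,k)(j\,k')$ is the same for all $k\ne k'$, which gives $\|J_j^m-J_j^n\|_2\le C/\sqrt m$. A Lipschitz function of self-adjoint matrices is Lipschitz in this norm, so $\|f(J_j^m)-f(J_j^n)\|_2\le C\|f\|/\sqrt m$.

Similarly, the trace of $f(J_j^n)f(J_k^n)$ is the same for all $j\ne k$. So the averages of $f(J_j^n)$ over $j\le m$ and over $j\le n$ differ in norm by at most $C\|f\|/\sqrt m$. Together these estimates give
$$\mathbb E_Y\big|\gamma_f(Y^{(m)})-\gamma_f(Y)\big|\le C\|f\|/\sqrt m . \tag{34}$$

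Finally, $\langle f\rangle_Y=n^{-1}\sum_m\mathbb E_Yf(c_m/n)$. Applying (34) to the functions $f(m\,\cdot/n)$ shows that
$$\langle f\rangle_Y=\gamma_{\tilde f}(Y)+O(\|f\|/\sqrt n),\qquad \tilde f(t)=\int_0^1f(tt')\,dt' .$$
The same holds for $Y^{(m)}$. The lemma now follows from (34) for $\tilde f$. ∎

### 5.2 Summation with a state-dependent phase shift

**Lemma 9.** Let $\|f\|\le\eta$ and $|\vartheta|\le\eta$, with $\eta$ small. Then, uniformly in $n$,
$$\Sigma_n:=\sum_{|Y|=n}M_{\delta+\langle f\rangle_Y}(Y)\,e^{\vartheta\Phi(Y)}=1+O(\eta).$$

*Proof.* Let $d(Y)$ be the number of boxes of content $0$. It bounds the number of boxes of any given content. Fix a small $\epsilon>0$, and let $s$ be complex with $|s-\delta|\le2\epsilon$. Put $s'=\operatorname{Re}s+i\sqrt{(\operatorname{Im}s)^2+\epsilon^2}$. Then
$$|W_{s'}(Y)|\ge(1+\epsilon^2/|s|^2)^{d(Y)}\,|W_s(Y)| .$$
So (33) gives $\sum_Y(1+d(Y))|M_s(Y)|\le Cn^{9\epsilon^2}$. For $\epsilon$ small enough, Cauchy's formula yields
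$$\sum_{|Y|=n}\big(1+d(Y)\big)\sup_{|s-\delta|\le\epsilon}\big(|M_s(Y)|+|\partial_sM_s(Y)|\big)\le Cn^{1/16}. \tag{35}$$

Let $m<n\le2m$. We apply coherence to each diagram of size $m$, at the value of $s$ attached to that diagram. This gives
$$\Sigma_m=\sum_{|Y|=n}\mathbb E_Y\Big[M_{\delta+\langle f\rangle_{Y^{(m)}}}(Y)\,e^{\vartheta\Phi(Y^{(m)})}\Big]. \tag{36}$$

Next, put $f_*(t)=-\log(|t|+n^{-1/4})$, so that $\|f_*\|\le Cn^{1/4}$. On both $Y$ and $Y^{(m)}$, the functionals $\Phi$ and $\langle f_*\rangle$ differ by at most $Cd(Y)n^{-1/4}\log n$. By Lemma 8,
$$\mathbb E_Y\big|\Phi(Y^{(m)})-\Phi(Y)\big|\le C\big(1+d(Y)\big)n^{-1/4}\log n .$$

We now compare (36) with $\Sigma_n$ term by term. Using this bound, Lemma 8, (35) and $e^{\vartheta\Phi}\le n^\eta$, we get
$$|\Sigma_n-\Sigma_m|\le C\eta\,n^{\eta+1/16-1/4}\log n .$$
For $\eta\le1/16$ these bounds are summable when $n$ is repeatedly halved. Since $\Sigma_1=1$, the lemma follows. ∎

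We return to (30). By (14),
$$s=\delta+\langle f\rangle_Y+O(1/L),\qquad f(t)=\eta\,\phi\big(u_F,\xi_\infty^{-1}(D+\eta t)\big),$$
and $\|f\|=O(\eta)$. Since $d(Y)\le\sqrt n$, dropping the term $O(1/L)$ changes $\log(L^{-s^2}W_s(Y))$ by $O(L^{-1/3})$. Moreover $\partial_z\log[L^{-z}(z)_n]=O(\log(1/\eta))$ for $z$ near $\alpha$. Hence
$$L^{-s^2}W_s(Y)=\frac{(\alpha)_n}{n!\,L^{\alpha}}\;M_{\delta+\langle f\rangle_Y}(Y)\,\exp O\Big(\eta\log\frac1\eta+L^{-1/3}\Big).$$
Lemma 9 with $\vartheta=\pm C\eta$ bounds the sum of (30) from above and from below. Since $\mathcal A>0$, we obtain, for $1\le n\le\eta_0L$,
$$\sum_{|Y|=n}S(Y)=\mathcal A\,\frac{(\alpha)_n}{n!\,L^\alpha}\Big[1+O\Big(\eta\log\frac1\eta+L^{-1/3}\Big)\Big]. \tag{37}$$

## 6 The quench in the thermodynamic limit: final result

**Theorem.** Assume (2). Let $\alpha\in(0,1)$ and $v_F>0$ be given by (10) and (11), and let $\mathcal A$ be given by (31).

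1. The amplitude $\mathcal A$ is strictly positive, and
$$|\langle\psi_1|\psi_2\rangle|^2=\mathcal A\,L^{-\alpha}\big[1+O(L^{-1}\log L)\big].$$

2. As $L\to\infty$, the distribution $\mathcal P_L$ of the injected energy converges weakly to a probability measure $\mathcal P$. As $\omega\to0$,
$$\mathcal P([0,\omega])=\frac{\mathcal A}{\Gamma(1+\alpha)}\Big(\frac\omega{\pi v_F}\Big)^{\alpha}\Big[1+O\Big(\omega\log\frac1\omega\Big)\Big].$$

3. The Loschmidt amplitude $\mathcal G(t)=\lim_L\mathcal G_L(t)$ exists for $\operatorname{Im}t\le0$, and
$$\lim_{T\to\infty}T^\alpha\,\mathcal G(Tt)=\frac{\mathcal A}{(i\pi v_Ft)^{\alpha}} .$$
The convergence is locally uniform for $\operatorname{Im}t<0$. For real $t$ it holds in the sense of tempered distributions.

*Proof.* The first statement is (30) for $Y=\emptyset$, together with Lemma 7. The convergence of $\mathcal P_L$ was proved in section 3.2.

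Let $\omega\le\omega_0$. By Proposition 5 and Lemma 3, $\mathcal P_L([0,\omega])$ equals, up to $o(1)$, the sum of $S(Y)$ over the diagrams with $|Y|\le\eta_0L$ and $E_Y-E_2\le\omega$. By (15),
$$E_Y-E_2=\pi v_F\,\eta\,\big(1+O(\eta)\big)+O(1/L).$$
This sum therefore lies between two sums of (37) over $n\le n_\pm$, with $n_\pm=(1\pm C\omega)\,\omega L/(\pi v_F)$. Since
$$\sum_{n\le n_\pm}\frac{(\alpha)_n}{n!}=\frac{(\alpha+1)_{n_\pm}}{n_\pm!}\sim\frac{n_\pm^\alpha}{\Gamma(1+\alpha)},$$
the second statement follows on letting $L\to\infty$.

In particular $\mathcal P([0,\omega])\le C\omega^\alpha$ for all $\omega$. The rescaled measures $T^\alpha\,d\mathcal P(\omega/T)$ obey the same bound, and they converge vaguely to
$$\frac{\mathcal A\,\omega^{\alpha-1}\,d\omega}{\Gamma(\alpha)\,(\pi v_F)^\alpha}.$$
They may therefore be integrated against $e^{-it\omega}$ with $\operatorname{Im}t<0$, or against a Schwartz function. This proves the third statement. ∎

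Neither $\alpha$ nor $\mathcal A$ depends on the field $h^+$ at the far end of the chain.

The exponent has the form predicted for a Luttinger liquid. Let $Z+K_IZ=1$ define the dressed charge, and let
$$n_d=\frac1{2\pi}\int_0^{u_F}(1+K_I)^{-1}(g_2'-g_1')$$
be the number of down spins displaced by the quench at fixed Fermi rapidity. Differentiating the equation for $F_0$ and integrating it against $Z$ gives $n_d=-Z(u_F)\delta$. Thus $\alpha=n_d^2/Z(u_F)^2$.

## 7 Conclusion

We have proved the Fermi-edge singularity for a boundary quench in the XXZ chain at non-zero magnetisation, with the thermodynamic limit taken first. The exponent and the amplitude of the threshold are those of the finite-size overlap of the two ground states.

In real time, the theorem describes the non-oscillating part of the Loschmidt amplitude. We have not controlled the oscillating terms that come from band edges or boundary bound states, so we make no pointwise claim for real $t$. The cases of zero magnetisation, of $\Delta<0$, and of ground states containing a boundary root also remain open.

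## A The linear integral equations

We prove Lemma 1. The first two parts follow the method of [23].

Let $f+K_If=\beta+\beta'p'$ with constants $\beta,\beta'$, and let $f^+$ be the restriction of $f$ to $\mathbb T\setminus I$, extended by zero. The Fourier transforms on $\mathbb T$ are
$$\hat K(k)=\frac{\sinh(\varpi-1)k}{\sinh\varpi k},\qquad \widehat{p'}(k)=2\pi\,\frac{\sinh(\varpi-\frac12)k}{\sinh\varpi k},$$
with the limit $\varpi\to\infty$ understood for $\Delta\ge1$. Put $\varpi'=\varpi-\frac12$, and define $\mathsf d$ and $P_y$ by
$$\hat{\mathsf d}(k)=\frac1{2\cosh(k/2)},\qquad \hat P_y(k)=\frac{\sinh(\varpi'-y)k}{\sinh\varpi'k}.$$

The function $P_y$ is the Poisson kernel of a strip of width $\varpi'$. It is positive for $0<y<\varpi'$, it changes sign under $y\mapsto2\varpi'-y$, and $\|P_y\|_1\le1$. The functions $\mathsf d$ and $P_{1/2}$ are even, non-negative and decreasing on the positive half of $\mathbb T$. So is $R=\mathsf d*P_{1/2}$, which has mass at most $1/2$ and satisfies $\hat R=\hat K/(1+\hat K)$. With $\tilde\beta=2\beta/(1+\hat K(0))$,
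$$f=\mathsf d*(\tilde\beta+P_{1/2}*f^+)+2\pi\beta'\mathsf d=\tfrac12\tilde\beta+2\pi\beta'\mathsf d+R*f^+ . \tag{A.1}$$

The transform of $\operatorname{Re}K(\cdot+iy)$ is $\hat K\cosh yk$, minus $\cosh(y-1)k$ when $y>1$. The transform of $\operatorname{Re}p'(\cdot+iy)$ is $\widehat{p'}\cosh yk$, minus $2\pi\cosh(y-\frac12)k$ when $y>\frac12$. Eliminating the restriction of $f$ to $I$ by (A.1), we find for $u=v+iy$ that
$$\operatorname{Re}f(u)=\tilde\beta+\tfrac12\big((P_y-P_{y-1})*f^+\big)(v),\qquad 1<y\le\varpi, \tag{A.2}$$
$$\operatorname{Re}[f(u)+f(i-u)]=\tilde\beta+\tfrac12\big((P_y+P_{1-y})*f^+\big)(v),\qquad 0<y<1. \tag{A.3}$$

**Proof of (i).** The Neumann series for (A.1) shows that $\rho>0$ and $Z>0$. Differentiating (10) gives $\partial_{u_F}\int_0^{u_F}\rho=\rho(u_F)Z(u_F)>0$. Integrating (A.1) gives
$$\int_I\rho=1-(1-\hat R(0))\int\rho^+ ,$$
which tends to $1$ as $I$ exhausts $\mathbb T$. So each $D\in(0,\frac12)$ is attained exactly once. Continuity in $\Delta$ follows from the implicit function theorem.

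**Proof of (ii).** We have $\varepsilon=BZ-\pi c_0\rho$, so $B>0$. Since $\varepsilon(\pm u_F)=0$, (A.1) gives
$$\varepsilon'=-2\pi c_0\,\mathsf d'+R*(\varepsilon')^+ .$$
On the open positive half of $\mathbb T$ we have $-\mathsf d'>0$ and $R(u-v)\ge R(u+v)$. Hence $\varepsilon'>0$ there.

Equation (A.1) also gives $0\le\varepsilon^+\le B$. If $\Delta\ge1$, all the kernels $P_y$ are positive and $\tilde\beta=B$, so the right sides of (A.2) and (A.3) are at least $B/2$. If $\Delta<1$, they are at least $\tilde\beta-B>0$.

It remains to treat the strip $\frac12\le y<1$. On its lower edge, $\operatorname{Re}\varepsilon$ is half of (A.3). On its upper edge, it is bounded below by (A.2) when $v\notin I$, and by (A.3) when $v\in I$, since then $\varepsilon(v)\le0$. The polar part $ic_0/(u-i/2)$ has non-negative real part in the strip. The minimum principle completes the proof of (12).

For $\Delta>1$, the function $\mathsf d$ is a rescaled Jacobi function $\operatorname{dn}$. By its addition formula, for $0\le y<\frac12$ the ratio $\operatorname{Re}\mathsf d(v+iy)/\mathsf d(v)$ attains a positive minimum $m_y$ at $v=\pi/2\zeta$. Continuing the first form of (A.1) analytically, we get
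$$\operatorname{Re}\varepsilon\big(\tfrac\pi{2\zeta}+iy\big)\ge m_y\,\varepsilon\big(\tfrac\pi{2\zeta}\big)>0 .$$

**Proof of (iii).** We have $\ell(\bar u)=-\ell(u)$ and $\partial_y\ell=-2\pi\operatorname{Re}\rho$. The function $\ell(u)+\ell(u-i)$ vanishes at $y=\frac12$. Integrating (A.3) for $\rho$ from $y=\frac12$ to $y=1$ gives
$$\ell(v+i)=-\pi\Big(\int_0^1P_y\,dy*\rho^+\Big)(v).$$
Since $\varpi'>\frac12$, the kernel $\int_0^1P_y\,dy$ is positive, so $\ell(v+i)<0$. In the strip $0<y<1$, the function $\ell$ is subharmonic and bounded above, and it vanishes on the real axis. It is therefore negative in the strip.

**Proof of (iv).** Let $f_b=\mathsf s\,\mathsf s'/(\mathsf s'^2+b^2\mathsf s^2)$. Then
$$F_0=\frac1\pi\int_{b_2}^{b_1}(1+K_I)^{-1}f_b\,db ,$$
and $b_1\ne b_2$. We first show that $K*f_b\le f_b$ on the positive half of $\mathbb T$.

If $b^2>\zeta^2$, then $f_b$ is a positive multiple of
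$$\mathsf f_y(v)=\operatorname{Re}\frac{\mathsf s'(v+iy)}{\mathsf s(v+iy)}=\frac{\mathsf s(2v)}{2\,(x(v)-x(iy))}$$
for some $0<y\le\varpi$. The other values of $b$ follow by the reflection $v\mapsto\pi/2\zeta-v$ or by continuity. The function $K*\mathsf f_y$ is the value at height $1$ of the bounded harmonic function equal to $\mathsf f_y$ at height $0$ and, if $\varpi<\infty$, to $0$ at height $\varpi$.

For $\Delta\ge1$, this value is $\mathsf f_{y+1}\le\mathsf f_y$. For $\Delta<1$ we use the maximum principle in the half-strip $v>0$.

- If $y\le\varpi-\frac12$, it gives $K*\mathsf f_y\le\mathsf f_{y+1}\le\mathsf f_y$.
- If $y>\varpi-\frac12$, then $\cos2\gamma y<0$, and $\mathsf f_y=\gamma\sinh2\gamma v/(\cosh2\gamma v-\cos2\gamma y)$ is concave for $v>0$. So $\mathsf f_y(\operatorname{Re}u)$ is a superharmonic majorant.

The kernel $K^-$ is positive on the open positive half of $\mathbb T$. Restricting the convolution to $I$ therefore gives $f_b-K_If_b\ge C^{-1}u$ on $[0,u_F]$. The same lower bound holds for
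$$(1+K_I)^{-1}f_b=(1-K_I^2)^{-1}(f_b-K_If_b).$$
So $F_0$ has a constant sign on $(0,u_F]$, and $F_0'(0)\ne0$. Finally, $K_IF_0$ has the same sign as $F_0$, so $|F_0|\le|g_1-g_2|/2\pi<1$. ∎
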